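\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

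\title{Hecke operators and the Quillen Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Quillen conjecture on the mod $2$ cohomology of $GL_n(\Z[\frac12])$, in all ranks and all degrees, for the summand on which each Hecke operator has its degree as its only eigenvalue. This summand is the cohomology of the \'etale model and is dual to the algebra of homological symbols. The remaining summands add up to the kernel of the restriction to the diagonal matrices. As a consequence, the original conjecture can fail in rank $n$ only if the absolute Galois group of $\Q$ has a nontrivial semisimple $n$-dimensional mod $2$ representation unramified outside $2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma_n$ be the discrete group $GL_n(\Z[\frac12])$ and $D_n\subset\Gamma_n$ the subgroup of diagonal matrices. Homology and cohomology have coefficients in $\F_2$ unless others are displayed. The inclusion $\Gamma_n\subset GL_n(\C)$ makes $H^*(\Gamma_n)$ a module over the ring $P_n:=H^*(BGL_n(\C))$ of Chern classes. Quillen \cite[Conjecture 14.7]{Q} conjectured that this module is \emph{free}; it is the basic case of his conjecture for rings of $S$-integers. In the terminology of Anton \cite{An}, this is the \emph{strong Quillen conjecture} in rank $n$. By \cite[p.~51]{HLS} it implies the \emph{weak Quillen conjecture}, which says that $H^*(\Gamma_n)\to H^*(D_n)$ is injective. Both hold for $n=2$ \cite{Mi} and $n=3$ \cite{He}. Both fail for $n\ge32$ \cite{Dw}, and in fact for $n\ge14$ \cite{HL}.

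The cohomology predicted by the conjecture is that of the \'etale model $f_n:B\Gamma_n\to BGL_n^{et}$ of Dwyer and Friedlander \cite{DF}, namely
\[
H^*(BGL_n^{et})\approx\F_2[w_1,\dots,w_n]\otimes\Lambda(e_1,e_3,\dots,e_{2n-1}).
\]
The map $f_n^*$ is injective, so a counterexample consists of extra classes. Two corrections have been proposed. Anton \cite{An}, working with cyclotomic rings at odd regular primes, keeps only the homology coming from the diagonal matrices, which he calls the \emph{algebra of homological symbols}. Rahm and Wendt \cite{RW} add hypotheses on the prime and on the finite subgroups. Neither correction says what the extra classes are.

In this article we show that Hecke operators separate the extra classes from the predicted ones. Let $\T$ be the commutative ring of Hecke operators at the primes $q\ge5$, and $\m\subset\T$ the ideal of operators of even degree. Each $H^i(\Gamma_n)$ is finite dimensional, so it is the direct sum of its localizations at the maximal ideals of $\T$. We call $H^*(\Gamma_n)_\m$ the \emph{Eisenstein summand}.

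\begin{theorem}\label{main1}
For every $n\ge1$, the map $f_n^*$ is an isomorphism
\[
H^*(BGL_n^{et})\approx H^*(\Gamma_n)_\m .
\]
In particular, the Eisenstein summand is free over $P_n$. A class in $H^*(\Gamma_n)$ restricts to zero on $D_n$ if and only if it is killed by a Hecke operator of odd degree.
\end{theorem}

Thus the Quillen conjecture becomes true in all ranks and all degrees after one localization. In homology, we obtain an intrinsic description of the homological symbols.

\begin{theorem}\label{main2}
The image of $H_*(D_n)\to H_*(\Gamma_n)$ is $H_*(\Gamma_n)_\m$. Moreover, $H_*(D_n)$ and $H_*(\Gamma_n)$ have the same image in $H_*(GL_n(\Q))$.
\end{theorem}

We also find that every failure of the original conjecture for $\Gamma_n$ has an arithmetic cause.

\begin{theorem}\label{main3}
If the strong Quillen conjecture fails in rank $n$, then there is a nontrivial continuous semisimple representation $\Gal(\overline\Q/\Q)\to GL_n(\overline\F_2)$ unramified outside $2$.
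\end{theorem}

For $n=2$ there is no such representation \cite{Ta}, which recovers the result of \cite{Mi}. In the other direction, the counterexample of \cite{HL} now shows that one exists for $n=14$. We do not determine the first rank in which the conjecture fails, and our method does not reach the general linear groups at odd primes.

Theorem \ref{main1} is deduced by Smith theory from a key result, Theorem \ref{sp}, on the group $Sp_{2n}(\Z[\sqrt2,\frac12])$. In characteristic zero, unexpected Eisenstein classes are excluded by a Galois argument: a $2$-extension unramified outside $6$ has only one prime above $2$. The difficulties are the torsion classes and the boundary. We control the torsion by perverse sheaves at the auxiliary prime $3$. The boundary drops out because unipotent groups over $\Z[\frac12]$ are acyclic.

The use of perversity to control torsion is due to Caraiani and Scholze \cite{CS1,CS2}, who apply it to generic systems of eigenvalues; see \cite{CHZ} for intersection cohomology. Our system is the least generic one. Smith theory for Hecke operators is due to Treumann and Venkatesh \cite{TV}, and finite $2$-groups are already the main tool in \cite{Dw}. The Galois argument is close to one used for elliptic curves in \cite{FKS}, and Lemma \ref{rbs} is a relative of results in \cite{CJ}. We rely on Arthur's classification \cite{Ar2}, whose remaining inputs are supplied by the preprints \cite{AGI,HD}.

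The paper is organized as follows. Hecke operators are reviewed in \S\ref{prelim}, and the Galois argument is given in \S\ref{galois}. In \S\ref{igusa} we apply it to Igusa varieties, and in \S\ref{ih} to mod $2$ intersection cohomology. The key result is proved in \S\ref{symp}, and the three theorems above in \S\ref{smith}.

\section{Hecke operator preliminaries}\label{prelim}

\begin{notation}
We put $L:=\Q(\sqrt2)$ and write $L_2$ for its completion at $\sqrt2$. The Weil restriction of $Sp_{2n}$ from $\Z[\sqrt2]$ to $\Z$ is denoted by $G^1$. The finite adeles away from a prime $p$ are denoted by $\A_f^p$. We fix a field isomorphism $\C\approx\overline\Q_2$.
\end{notation}

\subsection{The Eisenstein summand}
Let $\bG$ be one of $GL_n$, $Sp_{2n}$, $G^1$. For $k\ge1$ let $\Gamma_\bG(k)\subset\bG(\Z[\frac12])$ and $K(k)\subset\bG(\A_f^2)$ be the principal congruence subgroups of level $3^k$. Let $X$ be the quotient of $\bG(\R)$ by a maximal compact subgroup, and $\mathcal B$ the extended Bruhat--Tits building of $\bG(\Q_2)$. Put
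\begin{equation}\label{model}
\widetilde Z_\bG:=X\times\mathcal B\times\bG(\A_f^2)/K(k),\qquad Z_\bG:=\bG(\Q)\backslash\widetilde Z_\bG .
\end{equation}
The action of $\bG(\Q)$ is free. It is transitive on the last factor, by strong approximation and because $2$ generates $(\Z/3^k)^\times$. Hence $Z_\bG$ is a finite dimensional model for $B\Gamma_\bG(k)$. Its cohomology is finite dimensional \cite{BS}.

Let $\T_\bG$ be the tensor product of the spherical Hecke rings of $\bG(\Q_q)$ for $q\ge5$. It acts on $H^*(Z_\bG)$ through finite covering correspondences. The degree $\deg:\T_\bG\to\Z$ counts cosets, and $\m$ always denotes its kernel modulo $2$. The operators are built from restrictions, transfers and conjugations by elements of $\bG(\Z_{(3)})$. So the projection formula gives
\begin{equation}\label{proj}
T(ax)=a\,T(x),\qquad T(a)=\deg(T)\,a
\end{equation}
for every class $a$ that extends to $\bG(\Z_{(3)})$. This applies to classes from $B\bG(\R)$ and from $\bG(\F_3)$, and it holds for $\Gamma_n$ as well.

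\subsection{The diagonal matrices}
The space $BGL_n^{et}$ is, at the prime $2$, the homotopy fibre product of $BGL_n(\R)$ and $BGL_n(\F_3)$ over $BGL_n(\C)$, and $f_n$ lifts the natural maps to the first two spaces. We recall the following facts.

\begin{proposition}[\cite{DF,Mi,Dw}]\label{etale}
The ring $H^*(BGL_n^{et})$ is generated by the images of $H^*(BGL_n(\R))$ and $H^*(GL_n(\F_3))$. It is free over $P_n$, and it injects into $H^*(D_n)$.
\end{proposition}

\begin{lemma}\label{diag}
For $T\in\T$ and $x\in H^*(\Gamma_n)$ we have $(Tx)|_{D_n}=\deg(T)\,x|_{D_n}$.
\end{lemma}

\begin{proof}
Let $B\subset\Gamma_n$ be the upper triangular subgroup. Its unipotent part is nilpotent and uniquely $2$-divisible, hence acyclic. So every class on $B$ is inflated from $D_n$. Each coset occurring in $T$ has an upper triangular representative $g$. By the double coset formula, $(Tx)|_B$ is a sum, over the $B$-orbits of cosets, of transfers from $B\cap gBg^{-1}$ of the $g$-conjugate of $x|_B$. Conjugation by $g$ preserves diagonal entries, so this conjugate is a restriction of $x|_B$. Its transfer is therefore $x|_B$ times the size of the orbit.
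\end{proof}

\subsection{An operator at the prime $2$}
Let $I\subset Sp_{2n}(L_2)$ be the standard Iwahori subgroup, a pro-$2$ group, and let $\mathcal H$ be its Hecke ring. The parahoric subgroups $J\supset I$ correspond to the faces of an alcove, and $\dim J$ denotes the dimension of the face. Each index $[J:I]$ is odd, so $J$ defines an idempotent $e_J\in\mathcal H\otimes\Z_{(2)}$.

Identify the cocharacters of the diagonal torus with $\Z^n$. Let $W$ be the Weyl group and put $\rho:=(n,n-1,\dots,1)$. The Bernstein elements $\theta_x\in\mathcal H\otimes\Q$ satisfy $\theta_x\theta_y=\theta_{x+y}$, and $\theta_x=2^{-\rho\cdot x}[I\,x(\sqrt2)\,I]$ for dominant $x$. The element
\begin{equation}\label{z}
z:=2^{\rho\cdot\rho}\sum_{x\in W\rho}\theta_x
\end{equation}
lies in the centre of $\mathcal H$ \cite{Vi}. Its degree $\sum_x2^{\rho\cdot\rho+\rho\cdot x}$ is odd. We put
\[
\T^+:=\T_{G^1}[z],\qquad \n:=(\m,z-1)\subset\T^+ .
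\]

\begin{lemma}\label{deodhar}
For a module $M$ over $\mathcal H\otimes\F_2$, let $C(M)$ be the cochain complex of the alcove with terms $C^s(M)=\bigoplus_{\dim J=s}e_JM$. Then $z$ acts as the identity on its cohomology.
\end{lemma}

\begin{proof}
The modules $\bigoplus_{\dim J=s}(\mathcal H\otimes\F_2)e_J$ form a resolution of the character $\deg$ \cite[Theorem 3.12]{OS}, and they are projective. So $C(M)$ computes $\mathrm{Ext}^*(\deg,M)$, on which the centre acts through $\deg$.
\end{proof}

\section{Eisenstein automorphic representations}\label{galois}

\begin{lemma}\label{oneprime}
A continuous homomorphism from $\Gal(\overline L/L)$ to a pro-$2$ group, unramified at the finite places not dividing $6$, has the same image as its restriction to $\Gal(\overline L_2/L_2)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the maximal pro-$2$ extension of $\Q$ unramified at all primes $q\ge5$. None of $-1,\pm2,\pm3,\pm6$ is a square in $\Q_2$. So a decomposition group at $2$ surjects onto the Frattini quotient of $\Gal(\Omega/\Q)$, and hence equals $\Gal(\Omega/\Q)$. The homomorphism factors through $\Gal(\Omega/L)$.
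\end{proof}

For a decomposition $n=a+b_1+\dots+b_s$ with all $b_i\ge2$, let $H^1$ be the Weil restriction from $L$ to $\Q$ of the split group $Sp_{2a}\times\prod SO_{2b_i}$. Let $H$ be the connected group of tuples of similitudes with a common factor $\nu\in\mathbb G_m$, so that $H^1=\ker\nu$. For $s=0$ we write $G$ in place of $H$. These groups share a diagonal torus $\mathbf T$, and their dual groups embed in that of $G$.

\begin{definition}
A discrete automorphic representation $\pi$ of such a group $H$ is \emph{relevant} if it is unramified at all $q\ge5$, has Iwahori fixed vectors at $2$, and its infinitesimal character transfers to that of the trivial representation of $G$.
\end{definition}

A relevant $\pi$ has an unramified exponent at $2$. Its restriction to $H^1$ is a tuple $\alpha=(\alpha_1,\dots,\alpha_n)$ of nonzero complex numbers, which we consider up to $W$. The Satake parameters of $\pi$ and the rule $\theta_x\mapsto\alpha^x$ define a character $\chi_\pi$ of $\T^+$. We call a character $\T^+\to\C\approx\overline\Q_2$ \emph{Eisenstein} if it is integral and congruent to $\deg$ modulo the maximal ideal.

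\begin{proposition}\label{rigid}
If $\pi$ is relevant and $\chi_\pi$ is Eisenstein, then $H=G$ and $\pi$ is one dimensional.
\end{proposition}

\begin{proof}
By restricting automorphic forms we obtain from $\pi$ a discrete automorphic representation of $H^1$, unramified at all $q\ge5$. By \cite[Theorem 1.5.2]{Ar2}, each of its factors has a parameter. The sum of these parameters is
\[
\psi=\boxplus_i\,\tau_i[d_i],
\]
of dimension $2n+1$, with the $\tau_i$ self-dual and cuspidal on general linear groups over $L$. The associated isobaric representation $\Pi$ of $GL_{2n+1}$ has infinitesimal character $\{-n,\dots,n\}$ at both real places. Outside $6$ it is unramified, with the Satake parameters of $\pi$. Arthur packets respect cuspidal supports \cite[Proposition 4.1]{Mo}, so at $\sqrt2$ it has unramified cuspidal support $\{1,\alpha_i^{\pm1}\}$.

Up to twist, each cuspidal constituent of $\Pi$ is regular algebraic and self-dual. Therefore \cite[Theorem 2.1.1]{BLGGT} gives a semisimple representation
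\[
r:\Gal(\overline L/L)\to GL_{2n+1}(\overline\Q_2)
\]
with the following properties. It is unramified outside $6$, with Frobenius eigenvalues given by the Satake parameters. It is semistable at $\sqrt2$, with Hodge--Tate weights $-n,\dots,n$ for both embeddings. The eigenvalues of Frobenius on its filtered module are $1,\alpha_i^{\pm1}$.

Let $v$ be the valuation with $v(2)=1$, and arrange the numbers $|v(\alpha_i)|$ as $y_1\ge\dots\ge y_n$. Weak admissibility gives
\[
y_1+\dots+y_i\le\rho_1+\dots+\rho_i\qquad(1\le i\le n).
\]
The sum of these inequalities is $y\cdot\rho\le\rho\cdot\rho$. Since $\chi_\pi(z)$ is a unit, \eqref{z} gives $y\cdot\rho\ge\rho\cdot\rho$. Hence $y=\rho$. The Newton and Hodge polygons thus coincide and have distinct slopes. So the slope filtration consists of weakly admissible submodules, and $r$ is upper triangular on $\Gal(\overline L_2/L_2)$.

The trivial representation has Satake eigenvalues that are powers of an odd number. As $\chi_\pi$ is congruent to $\deg$, the semisimplified reduction of $r$ is trivial. So the image of $r$ is a pro-$2$ group. By Lemma \ref{oneprime}, $r$ is upper triangular, and hence a sum of de Rham characters. By strong multiplicity one for isobaric representations, every $\tau_i$ is a character, necessarily of order at most two.

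The infinitesimal character of $\tau_i[d_i]$ is then $\{\frac{d_i-1}2,\dots,\frac{1-d_i}2\}$. It is integral, so it contains $0$. But $0$ occurs only once for $\Pi$. Thus $\psi$ has a single summand, $H=G$, and $\psi=1[2n+1]$ because $\psi$ has trivial determinant. It follows that $G^1(\Q_q)$ acts trivially on $\pi$ for $q\ge5$. Strong approximation finishes the proof.
\end{proof}

\section{The Igusa varieties}\label{igusa}

The group $G$ belongs to a PEL Shimura datum of type C, unramified at $3$. It classifies polarized abelian varieties of dimension $2n$ with multiplication by $\Z[\sqrt2]$. Away from $3$ we use the level
\[
K^3:=K_2\prod_{q\ge5}G(\Z_q),\qquad K_2:=I\cdot\mathbf T(\Z_2),
\]
whose Hecke ring contains $\T_{G^1}\otimes\mathcal H$. This level is not neat. However, it has a neat normal subgroup of $2$-power index, and the quotient acts freely once the level at $3$ is a pro-$3$ group. Results quoted for neat level descend by taking derived invariants.

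Let $b$ be one of the finitely many isogeny classes of $3$-divisible groups attached to the datum, and $J_b$ its group of self-quasi-isogenies. Let $\Ig^b$ be the Igusa variety over $\overline\F_3$ of level $K^3$ and infinite level at $3$. Its cohomology is an admissible representation of $J_b$ with a commuting action of $\T^+$. Let $E$ be the space of locally constant $\F_2$-valued functions on $\Q_3^\times/3^\Z$, on which $J_b$ acts through $\nu$. The goal of this section is the following.

\begin{proposition}\label{virtual}
For every open pro-$3$ subgroup $K'\subset J_b$ we have
\[
\sum_i(-1)^i\,[H^i(\Ig^b)^{K'}_\n]=[E^{K'}]
\]
in the Grothendieck group of finite dimensional modules over the Hecke algebra $\F_2[K'\backslash J_b/K']$.
\end{proposition}

\subsection{The trace formula}
Write $[H_c]$ for the alternating sum of the groups $H^i_c(\Ig^b,\overline\Q_2)$. Some central element of $J_b$ acts as a power of Frobenius. For a test function $\phi$ on $J_b$, let $\phi^{(j)}$ be its translate by the $j$-th power of this element.

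\begin{theorem}[\cite{Sh}, {\cite[\S\S3, 7]{KS}}]\label{stf}
Let $f$ be a test function on $G(\A_f^3)$. For $j$ large,
\[
\tr(f\phi^{(j)}\mid[H_c])=\sum_H\iota(G,H)\,ST^H_e(f^Hf_3^{H,(j)}f^H_\infty).
\]
Here $H$ runs over the elliptic endoscopic data, $ST_e^H$ is the stable elliptic part of the trace formula, and $f^H$ is a transfer of $f$. The other two functions do not depend on $f$ and have the following properties.

\textup{(1)} $f_\infty^H$ is a linear combination of Euler--Poincar\'e functions of finite dimensional representations whose infinitesimal characters transfer to that of the trivial representation of $G$.

\textup{(2)} There is a finite list of parabolic subgroups $P=MN$ of $H_{\Q_3}$, with test functions $\phi_P$ on $M(\Q_3)$, central elements $c_P\in M(\Q_3)$ and constants $a_P\ne0$, all independent of $j$, such that for every irreducible $\pi_3$, with Jacquet modules $(\pi_3)_N$,
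\[
\tr\pi_3(f_3^{H,(j)})=\sum_Pa_P^j\tr(c_P^j\phi_P\mid(\pi_3)_N).
\]

Their successive endoscopic transfers can be chosen to have properties \textup{(1)} and \textup{(2)} as well.
\end{theorem}

\begin{lemma}\label{spectral}
For fixed $\phi$ there is an identity
\[
\tr(T\theta_x\phi\mid[H_c])=\sum_{H,\pi,\alpha}a(\pi,\alpha)\,\chi_\pi(T)\,\alpha^x
\]
for all $T\in\T_{G^1}$ and all strictly dominant $x$. The sum is finite. It runs over groups $H$ as in \S\ref{galois}, relevant representations $\pi$, and tuples $\alpha$ in the $W$-orbit attached to $\pi$. The coefficients do not depend on $T$ or $x$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{stf} to $f=T\theta_x$, and put $t=x(\sqrt2)$. We first describe the transfers of $f$.

Every element of $K_2tK_2$ is conjugate to a strongly regular element of $t\mathbf T(\Z_2)$. The normalized orbital integrals of $\theta_x$ are constant on the conjugates of this set and vanish elsewhere \cite{Ca}. Hence $\theta_x$ transfers to zero on an endoscopic group whose classical factors do not split over $L_2$. The spherical function $T$ transfers to zero if the datum is ramified at some $q\ge5$. The endoscopic groups of $Sp_{2a}$ and $SO_{2b}$ are products of symplectic and even orthogonal groups twisted by quadratic characters. By Lemma \ref{oneprime}, these characters are trivial for all data that contribute. So only the groups of \S\ref{galois} occur, with their standard embeddings of $L$-groups.

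For such an $H$, the fundamental lemma gives $T^H$ through the Satake isomorphism. The transfer factor is constant on $\mathbf T(\Q_2)$. So $\theta_x$ transfers to a fixed multiple of the sum of the Bernstein elements of $H$ attached to the $H$-dominant members of $Wx$. The trace of this sum on $\pi_2$ is computed on the Jacquet module \cite{Ca}. It vanishes unless $\pi_2$ has Iwahori fixed vectors, and then it is a linear combination of the $\alpha^x$ with coefficients independent of $x$. The transferred function has the same shape as $\theta_x$, so this discussion can be repeated.

Only strongly regular elements contribute, because of the support at $2$. The stabilization of the elliptic part $T_e^H$ of the trace formula reads
\[
ST_e^H=T_e^H-\sum_{H'\ne H}\iota(H,H')\,ST_e^{H'}.
\]
By induction on the dimension, the right side of Theorem \ref{stf} is a fixed linear combination of distributions $T_e^H$, evaluated at successive transfers.

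By (1) we may apply Arthur's formula \cite[Theorem 6.1]{Ar1}. It says that the trace on the discrete spectrum is $T_e^H$ plus terms indexed by proper cuspidal Levi subgroups. Here a Levi subgroup $M$ is cuspidal if $M/A_M$ has an anisotropic maximal torus over $\R$, where $A_M$ is the $\Q$-split centre. Since $L$ has two real places, the split centre of a proper Levi subgroup grows over $\R$. So there are no such terms, and $T_e^H$ is the trace on the discrete spectrum.

This proves the identity for $\phi^{(j)}$ when $j$ is large in terms of $T$ and $x$. By (2), the contributing $\pi$ have bounded level at $3$, so they lie in a finite set independent of $j$, $T$ and $x$. Again by (2), both sides are finite sums of exponential functions of $j$. Hence the identity extends to $j=0$.
\end{proof}

\subsection{Proof of Proposition \ref{virtual}}
Let $\Theta$ be the part of $[H_c]$ on which $\T^+$ has Eisenstein generalized eigenvalues. The characters $(T,x)\mapsto\chi(T)\alpha^x$ are linearly independent on strictly dominant $x$. So Lemma \ref{spectral} and Proposition \ref{rigid} show that $\T^+$ acts on $\Theta$ through $\deg$, and that $\tr(\phi\mid\Theta)$ is the contribution of the one dimensional representations of $G$.

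Suppose that $b$ is not basic. This contribution is the main term in \cite{KS}, where it is identified with the trace on $H_c^{2\dim\Ig^b}$. By \cite[Theorem A]{KS}, the dual space $H^0(\Ig^b,\overline\Q_2)$ is the sum of the characters $\eta_3\circ\nu$. Here $\eta$ runs over the finite order Hecke characters of $\Q$ that are unramified at all primes other than $3$. Their components $\eta_3$ are exactly the characters of $\Q_3^\times/3^\Z$.

If $b$ is basic, then $\Ig^b=G'(\Q)\backslash G'(\A_f)/K^3$ for a definite inner form $G'$ of $G$. The Hecke operators act semisimply on functions on this set. By the maximum principle and strong approximation, the functions with eigenvalues $\deg$ are those factoring through $\nu$. We obtain the same sum of characters.

Poincar\'e duality exchanges $H_c^*$ and $H^*$, up to a character of $J_b$ with values in $3^\Z$. It preserves the elements of $\T^+$, because $-1\in W$. So the Eisenstein part of $\sum(-1)^iH^i(\Ig^b,\overline\Q_2)$ is the space of locally constant functions on $\Q_3^\times/3^\Z$. Finally, $R\Gamma(\Ig^b/K',\Z_2)$ is a perfect complex with an action of both Hecke rings. Localize it at $\n$ and reduce modulo $2$. The Brauer--Nesbitt theorem gives the proposition.\qed

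\section{Intersection cohomology calculations}\label{ih}

Let $K_3\subset G(\Z_3)$ be the principal congruence subgroup of level $3^k$. Let $\Sh$ be the complex Shimura variety of level $K_3K^3$, of dimension $d=n(n+1)$, and $j:\Sh\to\Sh^*$ its minimal compactification. Its set of components is $\pi_0=(\Z/3^k)^\times$, and $\T^+$ preserves each component. Put
\[
IC:=j_{!*}(\Z_2[d])[-d],\qquad\mathcal C:=IC\otimes^L\F_2 .
\]
The perverse sheaf $IC[d]$ has no subobject supported on the boundary, so multiplication by $2$ is injective on it. Hence $\mathcal C[d]$ is perverse. Finite direct images commute with $j_{!*}$, so pullbacks, traces and Hecke operators extend from $\Sh$ to $IC$ and $\mathcal C$. There are natural maps $\F_2\to\mathcal C\to Rj_*\F_2$.

Identify $\C$ with the completion $C$ of $\overline\Q_3$ and regard $\Sh^*$ as a rigid space. The flag variety $\Fl$ of the Shimura datum is a product of two Lagrangian Grassmannians, one for each embedding of $L$. The Hodge--Tate period map \cite{Sc,CS1,Zh}
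\[
\pi_{HT}:\Sh^*\to[\Fl_C/K_3]
\]
commutes with all Hecke correspondences away from $3$. On $\Sh$, it pulls back the two tautological bundles to the two summands of the Lie algebra of the universal abelian scheme. As $K_3$ is pro-$3$, the target has cohomology $H^*(\Fl)$.

\begin{theorem}\label{ihthm}
For $k$ large and every component $Y^*$ of $\Sh^*$, pullback by $\pi_{HT}$ gives an isomorphism
\[
H^*(\Fl)\approx H^*(Y^*,\mathcal C)_\n .
\]
\end{theorem}

The proof is divided into three lemmas. Let $\overline\Fl$ be the flag variety over $\overline\F_3$. An \'etale $U\to\overline\Fl$ lifts uniquely to the formal flag variety over $\mathcal O_C$; let $U_\eta$ be the generic fibre of the lift. Since $K_3$ acts trivially on $\overline\Fl$, it acts on $U_\eta$. So $\pi_{HT}$ induces a morphism of \'etale sites
\[
\lambda:\Sh^*\to\overline\Fl,
\]
and $\T^+$ acts on $R\lambda_*\mathcal C$. We write $\chi$ for the Euler characteristic, and $\chi_\n$ for that of the cohomology localized at $\n$.

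\begin{lemma}\label{exact}
For $k$ large, $R\lambda_*$ preserves constructible complexes and perverse sheaves.
\end{lemma}

\begin{proof}
We follow \cite[\S6.1]{CS1}. By \cite[Theorems 3.1.2 and 4.1.1]{Sc}, $\overline\Fl$ has a finite cover by affine open sets $U_i$ with the following property. For $k$ large, $\lambda^{-1}U_i$ is affinoid, and the pullbacks to infinite level of finitely many given functions in $\mathcal O^+(U_{i,\eta})$ are congruent modulo $3$ to elements of $\mathcal O^+(\lambda^{-1}U_i)$. This is stated there for a smaller level at $2$ and for a compactification over which ours is finite. It passes to $\Sh^*$ by pullback and by averaging over a finite $2$-group.

Apply this to generators of the coordinate rings of the $U_i$ and to the functions defining their intersections. The formal spectra of the rings $\mathcal O^+(\lambda^{-1}U_i)$ then glue to a formal model of $\Sh^*$, whose special fibre has an affine morphism to $\overline\Fl$. The special fibre is proper because $\Sh^*$ is, so this morphism is finite. Thus $R\lambda_*$ is a nearby cycle functor followed by a finite direct image. Both have the stated properties \cite[Theorem 4.2]{BH}.
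\end{proof}

\begin{lemma}\label{boundary}
For every open $U\subset\overline\Fl$ we have
\[
\chi_\n(\lambda^{-1}U,\mathcal C)=\chi_\n(\lambda^{-1}U,Rj_*\F_2).
\]
\end{lemma}

\begin{proof}
The two complexes are reductions of $IC$ and $Rj_*\Z_2$. So it suffices to show that $IC\otimes\overline\Q_2$ and $Rj_*\overline\Q_2$ give the same virtual $\T^+$-module. We show that they have the same class in the Grothendieck group of Hecke equivariant constructible sheaves on the tower of varieties $\Sh^*$, with the level away from $3$ varying.

Let $\kappa:\Sh^{rb}\to\Sh^*$ be the projection from the reductive Borel--Serre compactification. Both complexes are direct images under $\kappa$ of weighted cohomology complexes \cite[\S19 and Theorem 23.2]{GHM}. These agree on $\Sh$. On the boundary stratum $S_P$ of type $P$, their cohomology sheaves are the local systems attached to certain algebraic representations of the Levi quotient \cite[\S17]{GHM}. So the difference of the two classes is a combination of sums
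\begin{equation}\label{alt}
\sum_i(-1)^i[R^i(\kappa|_{S_P})_!\mathcal V],
\end{equation}
with $P$ proper and $\mathcal V$ attached to an irreducible algebraic representation. The sheaves in \eqref{alt} are local systems on a stratum of $\Sh^*$, extended by zero. They have invariant lattices, so they are \'etale sheaves. We claim that \eqref{alt} vanishes.

The Levi quotient is $GL_{m_1}\times\dots\times GL_{m_s}\times Sp_{2m}$ over $L$, with $s\ge1$. The fibres of $\kappa|_{S_P}$ are locally symmetric spaces for arithmetic subgroups $\Delta$ of $\prod GL_{m_i}(L)$. Let $g_1$ be the first component and $|\cdot|_1,|\cdot|_2$ the real absolute values of $L$. The closed form
\[
d\log\bigl(|\det g_1|_1/|\det g_1|_2\bigr)
\]
is, up to a constant, a rational class $\xi\in H^1(S_P,\Q)$ invariant under all Hecke correspondences. Cup product with $\xi$ makes the sheaves in \eqref{alt} into an equivariant complex.

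This complex is exact. Indeed, $\Delta$ has a normal subgroup of finite index of the form $\Z\times\Delta'$, where $\xi$ vanishes on $\Delta'$ and $\Z$ is generated by a scalar matrix in $GL_{m_1}$ whose entry is a unit of infinite order. The corresponding cover of a fibre is a product with a circle, on which $\xi$ is nonzero. The monodromy of $\mathcal V$ along the circle is a scalar. So the compactly supported cohomology of the cover is a free module over $H^*(S^1)$, possibly zero, and $\xi$ acts exactly on it. Exactness survives taking invariants under a finite group, since the coefficients have characteristic zero.
\end{proof}

\begin{lemma}\label{euler}
For every open $U\subset\overline\Fl$ we have
\[
\chi_\n(\lambda^{-1}U,Rj_*\F_2)=|\pi_0|\,\chi(U).
\]
\end{lemma}

\begin{proof}
Let $\mathrm{Bun}_G$ be the stack of $G_{\Q_3}$-bundles on the Fargues--Fontaine curve, with strata $i_b$, and $BL:[\Fl_C/K_3]\to\mathrm{Bun}_G$ the Beauville--Laszlo map. We use two known facts.

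(a) The direct image of $\F_2$ under $\pi_{HT}|_\Sh$ is unchanged when $\Sh$ is replaced by its locus of good reduction. This is \cite[Theorem 1.10 and Lemma 4.6.2]{CS2} in the unitary case, and the description of the toroidal fibres of $\pi_{HT}$ on which it rests is extended to PEL data of types A and C in \cite{Sa}.

(b) The direct image from the locus of good reduction is $BL^*\mathcal F$, for a complex $\mathcal F$ with Hecke action on $\mathrm{Bun}_G$ such that $i_b^*\mathcal F=R\Gamma(\Ig^b)$ as a representation of $J_b$ \cite[Theorem 1.3]{Zh}, \cite[\S8]{DHKZ}.

So we must compute the Euler characteristic of $\Phi(\mathcal F_\n)$, where
\[
\Phi(\mathcal G):=R\Gamma([U_\eta/K_3],BL^*\mathcal G)
\]
and the localization $\mathcal F_\n$ is formed as a telescope. After base change to $C$, which does not change the category of sheaves on $\mathrm{Bun}_G$, the map $BL$ is cohomologically smooth \cite[Theorem IV.1.19, Corollary V.2.3]{FS}. So $\Phi$ is corepresentable. It commutes with direct sums, because $U_\eta$ is quasi-compact and $K_3$ is pro-$3$. The corepresenting object is therefore compact. By \cite[Theorem V.4.1]{FS} it lies in the thick subcategory generated by finitely many objects corepresenting functors $\mathcal G\mapsto(i_b^*\mathcal G)^{K'_b}$, with $K'_b\subset J_b$ open and pro-$3$.

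It follows that for an admissible representation $V$ of $J_b$, the complex $\Phi(i_{b!}V)$ has finite dimensional cohomology and vanishes if $V^{K'_b}=0$. Its Euler characteristic thus depends only on the composition factors of the Hecke module $V^{K'_b}$. Now filter by the strata. Proposition \ref{virtual} shows that $\Phi(\mathcal F_\n)$ has the same Euler characteristic as $\Phi(\mathcal E)$, where $\mathcal E$ is the sheaf with stalks $E$ pulled back along $\nu:\mathrm{Bun}_G\to\mathrm{Bun}_{\mathbb G_m}$.

The composite $\nu\circ BL$ factors through $[\mathrm{Spd}\,C/K_3]$. So $BL^*\mathcal E$ is the sheaf attached to the representation $E$ of $K_3$. The group $K_3$ acts trivially on $H^*(U_\eta)=H^*(U)$, and hence $\Phi(\mathcal E)$ has cohomology $H^*(U)\otimes E^{K_3}$. Finally $\dim E^{K_3}=|\pi_0|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ihthm}]
By Lemma \ref{exact}, $R\lambda_*\mathcal C[d]$ is a perverse sheaf on $\overline\Fl$. Its endomorphism ring is finite, so it has a direct summand $\mathcal P$ belonging to $\n$. The constant functions on the components give a map
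\[
\F_2^{\pi_0}[d]\to\mathcal P .
\]
This map is injective on $H^{-d}$, as we see by restricting to $\Sh$. Since $\F_2[d]$ is a simple perverse sheaf on $\overline\Fl$, the map is injective. Let $\mathcal P'$ be the cokernel.

By Lemmas \ref{boundary} and \ref{euler}, $\chi(U,\mathcal P')=0$ for all open $U$. Removing a closed point $x$ shows that the costalk of $\mathcal P'$ at $x$ has Euler characteristic zero. But at a general point of a component of its support, a nonzero perverse sheaf has a nonzero costalk concentrated in one degree. So $\mathcal P'=0$. Take cohomology and restrict to one component.
\end{proof}

\section{The symplectic group}\label{symp}

Fix $k$ as in Theorem \ref{ihthm} and put $\Gamma:=\Gamma_{G^1}(k)$, a congruence subgroup of $Sp_{2n}(\Z[\sqrt2,\frac12])$. Let $\sigma$ be the nontrivial automorphism of $L$.

\begin{theorem}\label{sp}
The map $H^*(BG^1(\R))\to H^*(\Gamma)_\m$ is surjective and has a $\sigma$-equivariant linear section.
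\end{theorem}

By strong approximation, the alcove is a strict fundamental domain for $\Gamma$ on $\mathcal B$. So $Z_{G^1}=\Gamma\backslash(X\times\mathcal B)$ is the homotopy colimit, over the faces of the alcove, of the varieties
\[
Y_J:=(\Gamma\cap J)\backslash X .
\]
These are the identity components of the Shimura varieties of level $J\cdot\mathbf T(\Z_2)$ at $2$. Let $\kappa:Y_J^{rb}\to Y_J^*$ denote their two compactifications as before. For a compatible system $\mathcal G$ of complexes on the $Y_J^*$, let $\mathbb H(\mathcal G)$ be the cohomology of the homotopy limit of the $R\Gamma(Y_J^*,\mathcal G)$. Thus $\mathbb H(Rj_*\F_2)=H^*(\Gamma)$. Everything in this section is compatible with $\sigma$, which is an automorphism of the Shimura datum, preserves each $J$, and exchanges the two factors of $\Fl$.

\begin{lemma}\label{rbs}
The map $\mathbb H(R\kappa_*\F_2)\to H^*(\Gamma)$ is an isomorphism.
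\end{lemma}

\begin{proof}
Let $\overline X$ be the Borel--Serre bordification \cite{BS}, with faces $e(P)$ indexed by the rational parabolic subgroups $P$. Let $N$ be the unipotent radical of $P$. The reductive bordification $X^{rb}$ replaces $e(P)$ by $X_P:=N(\R)\backslash e(P)$. The map in question is induced by the map of compact spaces
\[
\Gamma\backslash(\overline X\times\mathcal B)\to\Gamma\backslash(X^{rb}\times\mathcal B).
\]
It suffices to show that it induces an isomorphism on the compactly supported cohomology of each stratum. Let $\Gamma_P$ and $\Gamma_N$ be the intersections of $\Gamma$ with $P$ and $N$. Let $\overline e(P)$ be the closure of $e(P)$, and $\overline X_P:=N(\R)\backslash\overline e(P)$. We must compare the cohomology of the compact pairs
\[
\Gamma_P\backslash\bigl((\overline e(P),\partial\overline e(P))\times\mathcal B\bigr)\to\Gamma_P\backslash\bigl((\overline X_P,\partial\overline X_P)\times\mathcal B\bigr).
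\]

Divide first by $\Gamma_N$. Both sides become bundles over $(\overline X_P,\partial\overline X_P)$, with fibres $\Gamma_N\backslash(N(\R)\times\mathcal B)$ and $\Gamma_N\backslash\mathcal B$ respectively. The first fibre is a classifying space for $\Gamma_N$. This group is nilpotent and uniquely $2$-divisible, so it is acyclic. The second fibre equals $N(\Q_2)\backslash\mathcal B$, because $\Gamma_N$ is dense in $N(\Q_2)$. This is the extended building of the Levi quotient, which is contractible. So the map is a homology isomorphism at this stage. The group $\Gamma_P/\Gamma_N$ acts freely and properly on both sides, because the groups $\Gamma\cap J$ are neat. Hence the map of quotients is a homology isomorphism as well.
\end{proof}

\begin{lemma}\label{split}
The map $\mathbb H(\mathcal C)_\m\to H^*(\Gamma)_\m$ has a $\sigma$-equivariant section.
\end{lemma}

\begin{proof}
The boundary stratum of $Y_J^*$ of genus $n-m$ has complex codimension $m(2n-m+1)\ge m(m+1)$. The fibres of $\kappa$ over it compactify locally symmetric spaces for $GL_m(L)$, and have real dimension $m(m+1)-1$. So the restriction of $R\kappa_*\Z_2[d]$ to the boundary lies in perverse degrees $\le-1$. The corestriction of $IC[d]$ to the boundary lies in perverse degrees $\ge1$. Hence
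\[
\Hom(R\kappa_*\Z_2,IC[i])\to\Hom_{Y_J}(\Z_2,\Z_2[i])
\]
is bijective for $i\le0$. The same holds when $IC$ is replaced by its direct image from a smaller level. So the identity on the $Y_J$ extends to a map of systems $R\kappa_*\Z_2\to IC$, uniquely up to a contractible space of choices. Reducing modulo $2$, we factor the isomorphism of Lemma \ref{rbs} as
\[
\mathbb H(R\kappa_*\F_2)\to\mathbb H(\mathcal C)\to H^*(\Gamma).
\]
This gives a $\sigma$-equivariant section of the second map. That map is $\T_{G^1}$-linear, so we may project the section to the $\m$-summands.
\end{proof}

\begin{lemma}\label{constant}
Pullback by $\pi_{HT}$ gives an isomorphism $H^*(\Fl)\approx\mathbb H(\mathcal C)_\m$.
\end{lemma}

\begin{proof}
Put $M^t:=H^t(Y_I^*,\mathcal C)_\m$. The maps $Y_I\to Y_J$ have odd degree, so pullback identifies $H^t(Y_J^*,\mathcal C)_\m$ with $e_JM^t$. The spectral sequence of the homotopy limit therefore has
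\[
E_1^{s,t}=C^s(M^t)\Rightarrow\mathbb H^{s+t}(\mathcal C)_\m .
\]
By Lemma \ref{deodhar}, only the generalized eigenspace of $z$ for the eigenvalue $1$ contributes to $E_2$. By Theorem \ref{ihthm}, this eigenspace is $H^t(\Fl)$. Every $e_J$ is the identity on it, because $\pi_{HT}$ is defined on $Y_J^*$. So the map from the spectral sequence of the constant diagram $[\Fl_C/K_3]$ is an isomorphism on $E_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sp}]
We have $G^1(\R)\simeq U(n)\times U(n)$. Consider the maps
\[
H^*(BU(n)\times BU(n))\to H^*(\Fl)\to\mathbb H(\mathcal C)_\m\to H^*(\Gamma)_\m,
\]
where the first classifies the two tautological bundles. Their pullbacks by $\pi_{HT}$ are the summands of the Lie algebra bundle, compatibly with change of level at $2$. On $\Gamma\backslash(X\times\mathcal B)$ these summands are, up to duality, the bundles attached to the standard representations of the two factors $U(n)$. So the composite is the map in the theorem.

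The cohomology of a Lagrangian Grassmannian is generated by Chern classes. The first map is thus the tensor square of a surjection, and the tensor square of a linear section is $\sigma$-equivariant. The other two maps have equivariant sections by Lemmas \ref{constant} and \ref{split}.
\end{proof}

\section{A fixed point argument}\label{smith}

We pass from $G^1$ to $GL_n$ by two involutions $\sigma$ of a group $\bG$, with fixed group $\bH$. In the first case $\bG=G^1$, $\sigma$ is the Galois involution, and $\bH=Sp_{2n}$. In the second case $\bG=Sp_{2n}$, $\sigma$ is conjugation by $\mathrm{diag}(1_n,-1_n)$, and $\bH=GL_n$. The next proof adapts \cite[\S\S4--5]{TV} to the spaces \eqref{model}.

\begin{proposition}\label{descent}
In either case, suppose that $H^*(B\bG(\R))\to H^*(Z_\bG)_\m$ has a $\sigma$-equivariant linear section. Then $H^*(B\bH(\R))\to H^*(Z_\bH)_\m$ is surjective.
\end{proposition}

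\begin{proof}
We first find $Z_\bH$ in the fixed set. For odd $q$, a $\sigma$-stable self-dual lattice descends to $\Q_q$ in the first case, and splits into two dual summands in the second. Also, a pro-$3$ group has trivial $H^1$ under an involution. It follows that
\[
(\bG(\A_f^2)/K(k))^\sigma=\bH(\A_f^2)/K(k)^\sigma .
\]
The sets $X^\sigma$ and $\mathcal B^\sigma$ are nonempty and convex, hence contractible. So $Z':=\bH(\Q)\backslash\widetilde Z_\bG^\sigma$ is a model for $Z_\bH$, with the same Hecke action. A fixed point of $Z_\bG$ determines a class in $H^1(\sigma,\bG(\Q))$. This class is locally constant, and $Z'$ is the locus where it is trivial. Thus $Z'$ is open and closed in $Z_\bG^\sigma$.

Choose $T_0\in\T_\bG$ acting on $H^*(Z_\bG)$ as the projector onto the $\m$-summand, and put $T:=T_0\,\sigma(T_0)$. This operator has odd degree and acts as the same projector. Modulo $2$ it is given by a $\sigma$-stable set of pairs of cosets. So it acts on the equivariant cohomology $H^*_\sigma(Z_\bG)$ and on the spectral sequence converging to it. The summand on which $T$ is invertible has $E_2=H^*(\sigma,H^*(Z_\bG)_\m)$.

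Compare this with the spectral sequence for $B(\bG(\R)\rtimes\sigma)$. The latter degenerates: in the first case the group is equivalent to the wreath product of $U(n)$ with $\Z/2$, and in the second to $U(n)$ extended by complex conjugation. As in \eqref{proj}, its classes are fixed by $T$. By hypothesis, the comparison map is onto on $E_2$. Hence
\begin{equation}\label{onto}
H^*(B(\bG(\R)\rtimes\sigma))\to H^*_\sigma(Z_\bG)[T^{-1}]
\end{equation}
is surjective.

In degrees $N>\dim Z_\bG$, restriction is an isomorphism $H^N_\sigma(Z_\bG)\approx H^N_\sigma(Z_\bG^\sigma)$. The target has the summand
\[
H^N_\sigma(Z')=\bigoplus_iH^i(Z_\bH)\,u^{N-i},
\]
where $u$ generates $H^1(B\sigma)$. Over $Z_\bG^\sigma$, the correspondence $T$ is the union of a fixed part and a part on which $\sigma$ acts freely. The free part has no equivariant cohomology in degree $N$. The fixed part preserves the class in $H^1(\sigma,\bG(\Q))$, and over $Z'$ it is the operator $T'\in\T_\bH$ given by the fixed pairs of cosets. So $T$ acts on the summand as $T'$. Moreover, $\deg T'\equiv\deg T\pmod2$, so $T'\notin\m$.

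Now let $y\in H^i(Z_\bH)_\m$. Then $yu^{N-i}$ lies in the part where $T$ is invertible, so it is the restriction of a class in the image of \eqref{onto}. On $Z'\times B\sigma$ such a class comes from $B\bH(\R)\times B\sigma$. Comparing the coefficients of $u^{N-i}$ shows that $y$ comes from $B\bH(\R)$.
\end{proof}

\begin{corollary}\label{sw}
For $k$ large, $H^*(\Gamma_{GL_n}(k))_\m$ is generated by the Stiefel--Whitney classes.
\end{corollary}

\begin{proof}
By Theorem \ref{sp} and the first case of Proposition \ref{descent}, the map $H^*(BSp_{2n}(\R))\to H^*(Z_{Sp_{2n}})_\m$ is surjective. The second involution acts trivially on the source, so every linear section is equivariant. Apply the second case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $Q:=GL_n(\Z/3^k)=\Gamma_n/\Gamma_{GL_n}(k)$. The Hecke correspondences at level $3^k$ are pulled back from those for $\Gamma_n$. So we may localize the Hochschild--Serre spectral sequence:
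\[
H^*\bigl(Q,H^*(\Gamma_{GL_n}(k))_\m\bigr)\Rightarrow H^*(\Gamma_n)_\m .
\]
By Corollary \ref{sw} and \eqref{proj}, every class of the fibre extends to $H^*(\Gamma_n)_\m$. Hence $Q$ acts trivially and the spectral sequence degenerates. So $H^*(\Gamma_n)_\m$ is generated by the Stiefel--Whitney classes and the image of $H^*(Q)=H^*(GL_n(\F_3))$. By Proposition \ref{etale}, it is the image of the injective map $f_n^*$. It is therefore free over $P_n$ and injects into $H^*(D_n)$.

By Lemma \ref{diag}, all other summands of $H^*(\Gamma_n)$ restrict to zero on $D_n$. Their sum is thus the kernel of the restriction. It consists of the classes killed by some operator outside $\m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first statement is dual to the description of the kernel just given. For $y\in H_*(\Gamma_n)$ and $T\in\T$, the classes $Ty$ and $\deg(T)y$ have the same image in $H_*(GL_n(\Q))$, because inner automorphisms act trivially on homology. So all summands other than $H_*(\Gamma_n)_\m$ map to zero.
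\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If $H^*(\Gamma_n)$ is not free over $P_n$, then Theorem \ref{main1} shows that $H^*(\Gamma_n,\overline\F_2)$ contains a system of eigenvalues different from $\deg$. We extend it to the Hecke operators at $3$, which commute with $\T$. By the spectral sequence for the action on $\mathcal B$ and the Hochschild--Serre spectral sequence, the system occurs in the mod $2$ cohomology of a locally symmetric space for $GL_n$ of $2$-power level.

By \cite[Theorem 1.0.3]{Sc} there is a continuous semisimple representation $\overline r:\Gal(\overline\Q/\Q)\to GL_n(\overline\F_2)$, unramified outside $2$, attached to this system. The coefficients of the characteristic polynomial of Frobenius at an odd prime $q$ are the eigenvalues of the standard generators $T_{q,i}$. If $\overline r$ were trivial, these eigenvalues would be $\binom ni\equiv\deg T_{q,i}\pmod2$, a contradiction.
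\end{proof}

\end{document}
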